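\documentclass[12pt]{article}
\usepackage{amssymb,amsmath,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Prob}{{\bf P}}
\newcommand{\E}{{\bf E}}
\newcommand{\A}{\mathcal A}
\newcommand{\K}{\mathcal K}
\newcommand{\Part}{\mathcal P}
\newcommand{\eps}{\varepsilon}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\title{The area of the filled planar Brownian loop\\ has tail $2e^{\pi a}e^{-2\pi x}$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $\A$ be the area enclosed by a planar Brownian loop of duration one. Garban and Trujillo Ferreras showed that its mean is $\pi/5$. We prove that $\Prob(\A>x)\sim 2e^{\pi a}e^{-2\pi x}$, where $a$ is the area per unit time enclosed by a Brownian motion with drift. In fact the event $\{\A>x\}$ coincides, up to a negligible part, with the event that L\'evy's stochastic area exceeds $x-a/2$ in absolute value. As a consequence, we determine the fluctuations in the droplet model of Hammond and Peres, a loop of duration $T$ conditioned to enclose area $\pi T^2$. Its deviation from a circle has order $T^{1/2}$ and an explicit Gaussian limit. Its longest facet and its maximal roughness are asymptotic to explicit multiples of $T^{2/3}(\log T)^{1/3}$ and $T^{1/3}(\log T)^{2/3}$.
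\end{abstract}

\section{Introduction}

A closed Brownian path in the plane has two natural areas. L\'evy's stochastic area counts each point with its winding number. It is a quadratic functional of the path, and its law is classical \cite{levy}. The filled area counts once every point that the path separates from infinity, and much less is known about it. Garban and Trujillo Ferreras \cite{GT} computed its mean using $SLE_{8/3}$. Related questions, in which the perimeter or the radius is fixed instead of the duration, are studied in \cite{richard,BV}. In this paper we keep the duration fixed and go from the mean to the distribution.

One reason to care about large values of the filled area comes from phase separation. Hammond and Peres \cite{HP} proposed, as a model for the boundary of a droplet, a Brownian loop of duration $T$ conditioned to enclose area at least $\pi T^2$. They proved that the inradius and the outradius of the enclosed region differ from $T$ by at most $T^{2/3+\eps}$. For a droplet of radius $T$ one expects three exponents: $1/2$ for the deviation from the limit shape, $2/3$ for the length of the facets of the convex hull, and $1/3$ for the distance from the boundary to the convex hull. Gaussian fluctuations with exponent $1/2$ were obtained by Dobrushin and Hryniv \cite{DH} for graphs of random walks. The other two exponents were studied for random cluster droplets in \cite{alexander,UA,H1,H2}, and for an oriented walk in \cite{DP}. In particular, Hammond \cite{H1,H2} found the logarithmic corrections up to constants. To our knowledge, none of the three exponents had been established for the Brownian loop.

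We now fix the notation. Let $B_t$, $0\le t\le1$, be a standard Brownian bridge in $\C$ from $0$ to $0$. The \emph{hull} of a path $f$ is the complement of the unbounded component of the complement of its range, and $A(f)$ denotes the area of the hull. Put
\[
\A=A(B),\qquad S=\frac12\Im\int_0^1\overline{B_t}\,dB_t .
\]
L\'evy's formula gives $\Prob(S>x)=(1+e^{2\pi x})^{-1}$. Let $Z_t=t+\beta_t$, where $\beta$ is a standard planar Brownian motion, and define
\begin{equation}\label{defa}
a=\lim_{t\to\infty}\frac1t\,\E A(Z[0,t]).
\end{equation}
We will see that this limit exists and belongs to $(0,\infty)$. By scaling, every non-zero drift gives the same value.

\begin{theorem}\label{main}
As $x\to\infty$,
\[
\Prob\big(\{\A>x\}\,\triangle\,\{|S|>x-a/2\}\big)=o(e^{-2\pi x}).
\]
In particular,
\[
\Prob(\A>x)\sim 2e^{\pi a}e^{-2\pi x}.
\]
\end{theorem}

It follows that $\E(\A^k)\sim 2e^{\pi a}k!/(2\pi)^k$ as $k\to\infty$. It also follows that conditioning on a large filled area is asymptotically the same, in total variation, as conditioning on a large L\'evy area. The second conditioning is explicit. In the last section we use it to establish all three exponents in the model of Hammond and Peres. We identify the limit law of the inradius and the outradius. For the longest facet and the maximal roughness we obtain the logarithmic corrections together with their exact constants.

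Let us explain where the difficulty lies. Large deviation theory shows that a loop of large area is close to a circle, and gives the rate $2\pi$. To go further one would normally expand the functional around the circle. But $A$ is not even continuous in the uniform norm. On a circle of radius $\rho$, the path forms about $\rho^2$ small loops and fjords of area about $\rho^{-2}$. Together they change the area by an amount of order one, and hence change the probability by a constant factor. We show that their total contribution converges to $a/2$. We also show that it has exponential moments, so that the conditioning cannot gain from an atypical small-scale structure. The cutting of the path into nearly straight pieces, used for the first point, is inspired by the diamond decompositions of Ornstein--Zernike theory \cite{CIV}.

We do not obtain the whole law of $\A$, nor its variance, and we have no closed form for $a$.

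\section{Preliminaries}

The letters $c,C$ denote positive constants whose values may change. Time along a loop is read modulo $1$, and $\|f\|$ is the uniform norm. For an interval $I$, we write $|I|$ for its length and $kI$ for the concentric interval of length $k|I|$. If $I=[s,t]$, then
\[
S_I(f)=\frac12\Im\int_s^t\overline{(f_u-f_s)}\,df_u
\]
is the signed area between the arc $f(I)$ and its chord. We omit $I$ when it is the whole time interval. If $f$ is closed and $P$ is the polygon inscribed in $f$ along a partition into intervals $I$, then
\begin{equation}\label{chen}
S(f)=S(P)+\sum_I S_I(f).
\end{equation}

We use L\'evy's expansion \cite{levy}
\begin{equation}\label{fourier}
B_t=\sum_{k\ne0}\zeta_k(e^{2\pi ikt}-1),\qquad S=\pi\sum_{k\neq0}k|\zeta_k|^2 .
\end{equation}
Here the $\zeta_k$ are independent, rotation invariant complex Gaussian variables with $\E|\zeta_k|^2=1/(2\pi^2k^2)$, and the sums are limits of sums over $|k|\le n$. Set
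\[
\rho=|\zeta_1|,\qquad W_t=B_t-\zeta_1(e^{2\pi it}-1).
\]
After a rotation and a translation, $B$ has the law of
\[
\Gamma_t=\rho e^{2\pi it}+W_t .
\]
The variable $\pi\rho^2$ is exponential with parameter $2\pi$ and is independent of $W$. Moreover $S(\Gamma)=\pi\rho^2+S(W)$. By \eqref{fourier},
\begin{equation}\label{levymoments}
\E e^{3\pi S(W)}<\infty,\qquad
\E e^{2\pi S(W)}=\lim_{n\to\infty}\prod_{k=2}^n\frac{k}{k-1}\prod_{k=1}^n\frac{k}{k+1}=1 .
\end{equation}
For a fixed value of $\rho$, we call
\[
X_\rho=A(\Gamma)-S(\Gamma)
\]
the \emph{excess area}. It is a function of $W$.

\begin{lemma}\label{ac}
On any time interval of length at most $1/2$, the law of the increments of $W$ has density at most $C$ with respect to the law of the increments of planar Brownian motion.
\end{lemma}

\begin{proof}
The process $W$ is distributed as $\beta$ conditioned on $\int_0^1d\beta_t=0$ and $\int_0^1e^{-2\pi it}d\beta_t=0$. Let $I$ have length $1/2$. The functions $1$ and $e^{-2\pi it}$ are linearly independent on the complement of $I$. Given the increments on $I$, the two integrals therefore form a non-degenerate Gaussian vector, whose determinant of covariance does not depend on $I$. Its density at $0$ is bounded, and Bayes' formula gives the claim.
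\end{proof}

Let us check that the limit \eqref{defa} exists. For $s\geq 0$, the variable
\[
R=\sup_{u\ge -s}\big(|\beta_{s+u}-\beta_s|-|u|/2\big)
\]
has a second moment bounded uniformly in $s$. The parts of $Z$ before and after time $s$ lie within distance $R$ of two opposite cones of half-angle $\pi/6$ with vertex $Z_s$. These two neighborhoods are convex, so they contain the corresponding hulls, and their intersection has area at most $CR^2$. Thus $F(t)=\E A(Z[0,t])$ satisfies $F(s+t)\ge F(s)+F(t)-C$. By Fekete's lemma, the limit exists in $[0,\infty]$.

In each interval $[k,k+1]$, the path has a fixed positive probability to surround the unit disc centered at $Z_k$. On average, each of these discs meets a bounded number of the others. The Cauchy--Schwarz inequality then gives $a>0$. The finiteness of $a$ is part of Lemma~\ref{lln}.

\section{Extraction of the tail from the excess area}

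In this section we reduce Theorem~\ref{main} to two properties of $X_\rho$.

\begin{lemma}\label{extraction}
Suppose that, as $\rho\to\infty$,
\begin{itemize}
\item[(i)] $\E\big(e^{15\pi|X_\rho|};\,\|W\|\le\delta\rho\big)$ stays bounded, for some $\delta>0$;
\item[(ii)] $X_\rho$ converges in probability to a constant $b$.
\end{itemize}
Then $\Prob\big(\{\A>x\}\triangle\{|S|>x-b\}\big)=o(e^{-2\pi x})$.
\end{lemma}

\begin{proof}
We first show that the loop is close to a circle. By Schilder's theorem and the contraction principle \cite{DZ}, $B/\sqrt x$ satisfies a large deviation principle with speed $x$. The good rate function is $\mathcal I(f)=\frac12\int_0^1|f'|^2$, on closed paths started at $0$.

The functional $A$ is upper semicontinuous. Indeed, if $f_n\to f$ uniformly, then every compact subset of the unbounded component for $f$ eventually lies in the unbounded component for $f_n$. So $\{A\ge1\}$ is closed.

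The length $L$ of a closed path $f$ is at least the perimeter of its convex hull. The isoperimetric inequality gives
\[
\mathcal I(f)\ge L^2/2\ge2\pi A(f).
\]
When $A(f)\geq1$, the value $\mathcal I(f)=2\pi$ is attained only by circles of area one, traversed once at constant speed.

Let $G=\{\pi\rho^2>x/2,\ \|W\|<\delta\rho\}$, and let $G'$ be the same event for the loop $\overline B$. In terms of $B/\sqrt x$, the event $G\cup G'$ is a fixed open set that contains all these circles. Hence, for large $x$,
\begin{equation}\label{ldp}
\Prob\big(\{\A>x\}\setminus(G\cup G')\big)\le e^{-(2\pi+c)x}.
\end{equation}

Now write $\pi\rho^2=x+s$, so that $\A=x+s+S(W)+X_\rho$. Integrating over $s$, we find
\begin{equation}\label{integral}
e^{2\pi x}\,\Prob\big((\{\A>x\}\cap G)\triangle\{S>x-b\}\big)
=\int_{-x}^\infty2\pi e^{-2\pi s}\,p_x(s)\,ds,
\end{equation}
where
\[
p_x(s)=\Prob\Big(\big(\{s+S(W)+X_\rho>0\}\cap G\big)\triangle\{s+S(W)+b>0\}\Big)
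\]
is computed with $\rho=\sqrt{(x+s)/\pi}$ fixed. By (ii), $p_x(s)\to0$ for all but countably many $s$. By H\"older's inequality, \eqref{levymoments} and (i), for large $x$ and all $s>-x$,
\[
\E\big(e^{\frac{5\pi}2(S(W)+X_\rho)};G\big)
\le\big(\E e^{3\pi S(W)}\big)^{5/6}\,\E\big(e^{15\pi|X_\rho|};G\big)^{1/6}\le C .
\]
Markov's inequality gives $p_x(s)\le\min(1,Ce^{5\pi s/2})$. So \eqref{integral} tends to $0$ by dominated convergence.

The same holds with $G'$ and $-S$ in place of $G$ and $S$. Together with \eqref{ldp}, this proves the lemma.
\end{proof}

\section{Study of the excess area, and proof of Theorem~\ref{main}}

We prove the following two lemmas, in which $\rho$ is deterministic. With Lemma~\ref{extraction} and L\'evy's formula, they imply Theorem~\ref{main}.

\begin{lemma}\label{moments}
For every $q>0$ there is $\delta>0$ such that
\[
\limsup_{\rho\to\infty}\E\big(e^{q|X_\rho|};\,\|W\|\le\delta\rho\big)<\infty .
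\]
\end{lemma}

\begin{lemma}\label{lln}
The constant $a$ is finite, and $X_\rho\to a/2$ in probability as $\rho\to\infty$.
\end{lemma}

\begin{proof}[Proof of Lemma~\ref{moments}]
We compare $\Gamma$ with an inscribed polygon whose sides are long only where the path behaves badly.

Let $\eta\le1/128$ be a power of $2$, to be chosen later, and put $\delta=\eta/200$. Let $\tau$ be the power of $2$ in $(\rho^{-2}/2,\rho^{-2}]$. We take $\rho$ so large that $\tau\le\eta$, and we work on the event $\|W\|\le\delta\rho$.

Call a dyadic interval $I$ \emph{calm} if the oscillation of $W$ on $5I$ is at most $\rho|I|/100$. All dyadic intervals of length $\eta$ are calm. Starting from them, cut an interval in two whenever it is longer than $\tau$ and both halves are calm. Let $\Part$ be the resulting partition. For $t\in I\in\Part$ and every real $s$,
\begin{equation}\label{cone}
|W_s-W_t|\le\frac{\rho}{100}\max(|s-t|,|I|).
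\end{equation}
For $|s-t|\ge\eta$ this follows from $\|W\|\le\delta\rho$. Otherwise, let $J$ be the longest dyadic interval containing $I$ with $|J|\le\max(|s-t|,|I|)$. Then $J$ is calm and $s\in5J$, which gives \eqref{cone}.

Let $\Theta_t=2\pi t+\arg(1+e^{-2\pi it}W_t/\rho)$ be the continuous argument of $\Gamma$. The function $\arg(1+w)$ is $2$-Lipschitz for $|w|\le1/2$. So \eqref{cone} implies
\begin{equation}\label{angle}
|\Theta_s-\Theta_t-2\pi(s-t)|\le\frac1{10}\max(|s-t|,|I|).
\end{equation}
In particular, the increment of $\Theta$ over $I$ lies between $6|I|$ and $7|I|$. The polygon $P$ inscribed in $\Gamma$ along $\Part$ therefore bounds a region $P^\circ$ that is star-shaped about $0$, with area $S(P)$. The rays through its vertices cut the plane into sectors $V_I$.

Let $t$ be the left endpoint of $I$. By \eqref{angle}, $\Gamma$ visits $V_I$ only at times within $2|I|$ of $t$. Hence $\Gamma\cap V_I$ and $P\cap V_I$ lie in the disc of radius $13\rho|I|$ about $\Gamma_t$. A point of $V_I$ outside this disc can be joined along its ray to $0$ or to $\infty$ without meeting $\Gamma$ or $P$. Since $\Gamma$ winds once around $0$, such a point belongs to the hull of $\Gamma$ exactly when it belongs to $P^\circ$. Thus
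\[
|A(\Gamma)-S(P)|\le C\sum_{I\in\Part}\rho^2|I|^2.
\]
On $I$, the circular part of $\Gamma$ has length $2\pi\rho|I|$, and $W$ has oscillation at most $\rho|I|$. An integration by parts gives $|S_I(\Gamma)-S_I(W)|\le C\rho^2|I|^2$. By \eqref{chen},
\[
|X_\rho|\le\sum_{I\in\Part}Y_I,\qquad\text{where}\quad Y_I=C\rho^2|I|^2+|S_I(W)| .
\]

We now bound this sum by one over deterministic intervals. Write $\eta=2^n\tau$. For a dyadic interval $I$ of length $2^k\tau$, with $1\le k\le n$, let $N_I$ be the event that one of its halves is not calm. For $k=0$, let $N_I$ be the sure event. Then $I\in\Part$ implies $N_I$, and $Y_I1_{N_I}$ depends only on the increments of $W$ on $3I$.

Sort the intervals of length $2^k\tau$ into $16$ classes, according to the quarter of $[0,1]$ that contains them and to their rank modulo $4$. Let $U_{k,j}$ be the sum of $Y_I1_{N_I}$ over the $j$th class. Then
\[
|X_\rho|\le\sum_{k=0}^n\sum_{j=1}^{16}U_{k,j}.
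\]
Within one class, the intervals $3I$ are disjoint and lie in a common interval of length $1/2$. By Lemma~\ref{ac}, at the cost of a factor $C$, we may estimate $\E e^{\lambda U_{k,j}}$ with a Brownian motion in place of $W$. The terms of $U_{k,j}$ are then independent.

For Brownian motion, $\Prob(N_I)\le Ce^{-c2^k}$. Also $Y_I/|I|\le C2^k+|S_I|/|I|$, and $S_I/|I|$ has a fixed law with a finite exponential moment. By the Cauchy--Schwarz inequality, there is an absolute constant $c_1>0$ such that
\[
\E\big(e^{2c_1Y_I/|I|};N_I\big)\le Ce^{-c2^k}.
\]
Use $e^y\le1+ye^y$. For $0\le\lambda\le c_1/|I|$ we obtain
\[
\E\exp(\lambda Y_I1_{N_I})\le1+C\lambda|I|e^{-c2^k}.
\]
A class has at most $1/|I|$ members. Returning to $W$, we conclude that
\[
\E e^{\lambda U_{k,j}}\le C\exp\big(C\lambda e^{-c2^k}\big)\qquad\text{for }0\le\lambda\le c_1/(2^k\tau).
\]

Finally, put $p_k=2^{k-n}/32$, so that $\sum_{k,j}p_k\le1$. Choose $\eta$ with $32q\eta\le c_1$. Then $\lambda=q/p_k$ is in the allowed range, and H\"older's inequality gives
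\[
\E\exp\Big(q\sum_{k,j}U_{k,j}\Big)\le\prod_{k,j}\big(\E e^{qU_{k,j}/p_k}\big)^{p_k}
\le C\exp\Big(Cq\sum_{k\ge0}e^{-c2^k}\Big).
\]
This bound does not depend on $\rho$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lln}]
We define the excess area of an open arc. We then show that $X_\rho$ is essentially a sum of independent quantities of this kind. The argument uses a topological fact, Lemma~\ref{fjord}, which is proved at the end of the section.

\medskip\noindent\emph{The excess area of an arc.}
Let $\omega$ be a path with distinct endpoints. Let $\omega^*$ be the curve obtained by adding to $\omega$ the two half-lines that extend its chord. The complement of $\omega^*$ has two unbounded components, one on the left and one on the right. Let $H(\omega)$ be the complement of the right one. Let $H_0$ be the closed half-plane to the left of the chord. Set
\[
\chi_\omega=1_{H(\omega)}-1_{H_0},\qquad \xi(\omega)=\int_\C\chi_\omega-S(\omega).
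\]
The function $\chi_\omega$ vanishes outside the convex hull of $\omega$. A reflection exchanges left and right and changes the sign of $S$. Therefore
\begin{equation}\label{mirror}
\xi(\omega)+\xi(\overline\omega)=A^*(\omega),
\end{equation}
where $A^*(\omega)$ is the area of the complement of the two unbounded components.

\medskip\noindent\emph{Decomposition of $X_\rho$.}
Put
\[
m=4\lceil\rho^{3/2}\rceil,\qquad h=1/m,\qquad \ell=\rho^{-2}\log^2\rho,\qquad r=\rho\ell .
\]
Cut $[0,1]$ into $m$ blocks $J$ of length $h$, and let $\omega_J$ be the restriction of $\Gamma$ to $J$. We use Lemma~\ref{ac} and the Brownian modulus of continuity. With probability tending to one, $\|W\|\le\sqrt\rho$ and
\[
|W_s-W_t|\le\frac{\rho}{100}\max(|s-t|,\ell)\qquad\text{for all }s,t.
\]
Assume that this is so. Then \eqref{angle} holds for the blocks. The inscribed polygon $P$ again bounds a star-shaped region $P^\circ$ and defines sectors $V_J$.

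Fix $J$. Choose Euclidean coordinates in which its chord runs from $0$ to $d>0$. The center of the circle then lies above the chord. For large $\rho$, the sides of $V_J$ make an angle at most $1/100$ with the vertical, and
\begin{equation}\label{straight}
|\Gamma_t-\Gamma_s-2\pi\rho(t-s)|\le\frac{\rho}{20}\max(|t-s|,\ell),\qquad s,t\in3J .
\end{equation}
So on $3J$ the real part of $\Gamma$ never decreases by more than $r$. The convex hull $K_J$ of $\omega_J$ satisfies
\begin{equation}\label{diamond}
K_J\subset\Big\{-r\le\Re z\le d+r,\quad |\Im z|\le r+\tfrac1{100}\min(\Re z,\,d-\Re z)\Big\}.
\end{equation}

Let $\mathcal N$ be the union of the discs of radius $C_1r$ about the vertices of $P$, where $C_1$ is a large absolute constant. We claim that, for $z\notin\mathcal N\cup P$,
\begin{equation}\label{claim}
1_{\operatorname{hull}(\Gamma)}(z)-1_{P^\circ}(z)=\sum_{J}\chi_{\omega_J}(z).
\end{equation}
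Suppose that $z\in V_J$. By \eqref{diamond}, the other sets $K_{J'}$ meet $V_J$ only within distance $O(r)$ of the vertices. So only the term of index $J$ can be non-zero.

If $z\notin K_J$, this term vanishes too. The ray through $z$ either meets no $K_{J'}$ other than the convex set $K_J$, or meets all of these sets only within distance $O(r)$ of one vertex. In both cases $z$ is joined along its ray to the center or to infinity without meeting $\Gamma$ or $P$. The left side of \eqref{claim} is then zero.

If $z\in K_J$, then $6r\le\Re z\le d-6r$. Consider the rectangle
\[
Q=[-d/2,\,3d/2]\times[-d/2,\,d/2].
\]
The loop $\Gamma$ visits $Q$ only during $3J$. The top side of $Q$ is joined to the center, and the bottom side to infinity, off $\Gamma$. So Lemma~\ref{fjord}(b) applies to $\Gamma$. It also applies to $\omega_J^*$. These two curves coincide in the part of $Q$ where $|\Re w-\Re z|\le4r$. Hence $z$ lies in the hull of $\Gamma$ exactly when $z\in H(\omega_J)$. Likewise $z\in P^\circ$ exactly when $z\in H_0$. This proves \eqref{claim}.

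On $\mathcal N$, both sides of \eqref{claim} are bounded by $2$. Integrating and using \eqref{chen}, we obtain
\begin{equation}\label{sum}
X_\rho=\sum_J\xi(\omega_J)+O(mr^2),
\end{equation}
and $mr^2=O(\rho^{-1/2}\log^4\rho)$ tends to $0$.

\medskip\noindent\emph{The mean contribution of an arc.}
Let $\omega=Z[0,M]$, with $M$ large, and put $r'=\log^2M$. Outside an event of probability at most $M^{-10}$,
\[
|\beta_t-\beta_s|\le\max(|t-s|,r')/1000\qquad\text{for all }s,t\le M .
\]
In that case, in coordinates adapted to the chord, the real part of $\omega^*$ never decreases by more than $r'$, and \eqref{diamond} holds with $r'$ in place of $r$.

Consider a bounded component of $\C\setminus\omega^*$. It lies in the convex hull of $\omega$, and by Lemma~\ref{fjord}(a) its horizontal width is at most $4r'$. If its boundary is contained in $\omega$, then it lies in the hull of $\omega$. Otherwise it touches one of the two half-lines, so it lies within distance $Cr'$ of an endpoint. Thus $0\le A^*(\omega)-A(\omega)\le Cr'^2$.

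The exceptional event contributes $o(1)$ to the expectations, since the fourth moment of the diameter of $\omega$ is $O(M^4)$. The law of $Z$ is invariant under complex conjugation. So \eqref{mirror} gives
\begin{equation}\label{mean}
\E\xi(Z[0,M])=\tfrac12\E A(Z[0,M])+O(\log^4M).
\end{equation}
We also have the crude bound $\E\big(\xi(Z[0,M])^2\big)=O(M^4)$.

\medskip\noindent\emph{Conclusion.}
Consider the part of the sum \eqref{sum} that comes from one quarter of $[0,1]$. To prove that it concentrates, we may replace $W$ by a Brownian motion, by Lemma~\ref{ac}.

Next, replace the velocity of $\rho e^{2\pi it}$ on each block by its value at the start of the block. The squared Cameron--Martin norm of this change is $O(\rho^2h^2)=O(1/\rho)$. So the law changes by $o(1)$ in total variation.

The variables $\xi(\omega_J)$ are now independent. By scaling, each has the law of $v^{-2}\xi(Z[0,M])$, where $v=2\pi\rho$ and $M=v^2h$ is of order $\rho^{1/2}$. Their sum has mean $\E\xi(Z[0,M])/(4M)$ and variance $O(mv^{-4}M^4)=O(\rho^{-1/2})$. Adding the four quarters and using \eqref{mean}, we find that
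\[
X_\rho-\frac{\E A(Z[0,M])}{2M}\longrightarrow0\qquad\text{in probability.}
\]
By Lemma~\ref{moments}, $X_\rho$ is tight as $\rho\to\infty$. Hence $a<\infty$, and $X_\rho\to a/2$.
\end{proof}

It remains to prove the topological fact. It says that a path which almost never moves backwards cannot form long fjords.

\begin{lemma}\label{fjord}
Let $Q$ be a closed rectangle with horizontal and vertical sides. Let $K$ be a closed set such that the top and bottom sides of $Q$ lie in different components of $\C\setminus K$. Suppose that $K\cap Q=\gamma\cap Q$, where $\gamma$ is a path with $\Re\gamma_t\ge\Re\gamma_s-r$ for all $s\le t$.
\begin{itemize}
\item[(a)] If a path in $Q\setminus K$ crosses a vertical strip of width $4r$, then a vertical segment in that strip joins it to the top or the bottom of $Q$ and avoids $K$.
\item[(b)] Let $z\in Q$ be at distance more than $4r$ from the vertical sides. Then $z$ is in the component of the bottom side if and only if it is joined to that side in $(Q\setminus K)\cap\{w:|\Re w-\Re z|\le4r\}$.
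\end{itemize}
\end{lemma}

\begin{proof}
For (a), extract from the path a simple arc $\sigma$ crossing the strip. It cuts the strip into an upper and a lower part. Let $\Lambda$ be the middle line of the strip. If $\gamma$ misses $\Lambda$, there is nothing to prove.

Otherwise, between its first and last visits to $\Lambda$, the path $\gamma$ stays within distance $r$ of $\Lambda$. This piece of $\gamma$ is connected and misses $\sigma$, so it lies in one of the two parts. Say that it lies in the lower one. The half-line of $\Lambda$ above the highest point of $\sigma\cap\Lambda$ lies in the upper part, so it misses $\gamma$. The other case is symmetric.

For (b), follow a path in $\C\setminus K$ from $z$ to the bottom side. Stop it when it reaches that side or the line $\Re w=\Re z\pm4r$. It cannot meet the top side, so it has stayed in $Q$. If it has not reached the bottom side, apply (a). The resulting segment cannot lead to the top side, so it leads to the bottom side.
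\end{proof}

\section{The shape of a loop of large area}

Let $H_T$ be the hull of a Brownian loop of duration $T$, conditioned to have area larger than $\pi T^2$. Let $R_{\rm out}$ be the radius of the smallest disc containing $H_T$, and $R_{\rm in}$ the radius of the largest disc contained in $H_T$. A \emph{facet} is a maximal segment in the boundary of the convex hull of $H_T$. Let $\mathrm{MFL}$ be the length of the longest facet. Let $\mathrm{MLR}$, the maximal local roughness, be the largest distance from a point of $\partial H_T$ to the boundary of the convex hull.

Let $g_n$ be independent, rotation invariant complex Gaussian variables with $\E|g_n|^2=1$, and define
\[
u(\theta)=\frac1\pi\sum_{n\ge2}\frac{\Re(g_ne^{in\theta})}{\sqrt{n^2-1}},\qquad
u_z(\theta)=u(\theta)+\Re(\overline ze^{i\theta}).
\]

\begin{theorem}\label{global}
There is a coupling of $H_T$ with $u$, and there are random $\eps_T\to0$ in probability, such that a translate of $H_T$ lies between the two regions
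\[
\big\{re^{i\theta}:\ 0\le r\le T+\sqrt T\,(u(\theta)\pm\eps_T)\big\}.
\]
In particular, as $T\to\infty$,
\[
\Big(\frac{R_{\rm out}-T}{\sqrt T},\frac{R_{\rm in}-T}{\sqrt T}\Big)\longrightarrow
\Big(\min_{z\in\C}\max_\theta u_z(\theta),\ \max_{z\in\C}\min_\theta u_z(\theta)\Big)
\]
in law.
\end{theorem}

\begin{theorem}\label{local}
As $T\to\infty$, in probability,
\[
\frac{\mathrm{MFL}}{T^{2/3}(\log T)^{1/3}}\longrightarrow\Big(\frac4\pi\Big)^{1/3},
\qquad
\frac{\mathrm{MLR}}{T^{1/3}(\log T)^{2/3}}\longrightarrow\frac18\Big(\frac3{\pi^2}\Big)^{1/3}.
\]
\end{theorem}

\noindent{\bf Remark.} Each $u_z$ has mean zero and is not identically zero. So the first limit in Theorem~\ref{global} is almost surely positive, and the second is almost surely negative. The bound $T^{2/3+\eps}$ of \cite{HP} is thus replaced by the exact order $T^{1/2}$.

\begin{proof}[Proof of Theorem~\ref{global}]
By scaling, $H_T$ is $\sqrt T$ times the hull of $B$ conditioned on $\A>x$, with $x=\pi T$. By Theorem~\ref{main} we may condition on $|S|>x-a/2$ instead. By symmetry we may condition on $S>x-a/2$.

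Put $s=\pi\rho^2-x$. The conditional density of $(s,W)$ with respect to $ds\otimes\Prob(dW)$ converges pointwise to
\begin{equation}\label{limitlaw}
2\pi e^{-2\pi s-\pi a}\,1_{\{s+S(W)+a/2>0\}} .
\end{equation}
By \eqref{levymoments}, this is a probability density. So the convergence holds in total variation, by Scheff\'e's lemma. In particular $\rho-\sqrt T\to0$ in probability.

Under \eqref{limitlaw}, the law of $W$ is its original law weighted by $e^{2\pi S(W)}$. By \eqref{fourier}, the $\zeta_k$ with $k\ne0,1$ remain independent Gaussian variables, now with
\[
\E|\zeta_k|^2=\frac1{2\pi^2k(k-1)}.
\]
Consider the radial displacement $\Re(e^{-i\theta}W_{\theta/2\pi})$. It has no constant term. For $n\ge2$, its term of frequency $n$ is $\Re\big((\zeta_{n+1}+\overline{\zeta_{1-n}})e^{in\theta}\big)$, and
\[
\E\big|\zeta_{n+1}+\overline{\zeta_{1-n}}\big|^2=\frac1{2\pi^2}\Big(\frac1{n(n+1)}+\frac1{n(n-1)}\Big)=\frac1{\pi^2(n^2-1)}.
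\]
The term of frequency one is removed by adding a constant to $W$, that is, by a translation. After this translation, the radial displacement has the law of $u$.

For a fixed continuous $W$, uniformly in $t$,
\[
|\Gamma_t|=\rho+\Re(e^{-2\pi it}W_t)+O(1/\rho),\qquad\Theta_t=2\pi t+O(1/\rho).
\]
So $\Gamma$ winds once around $0$ and lies between the polar graphs $r=\rho+u(\theta)\pm o(1)$. Its hull lies between the regions that they bound. This proves the first statement, since the law of $u$ is invariant under rotations and reflections.

The centers of the two optimal discs are at bounded distance from the origin. Moving the origin to $-z$ replaces $u$ by $u_z+o(1)$. The second statement follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{local}]
By \eqref{limitlaw} and dominated convergence, it is enough to prove the theorem for $\rho\Gamma$, with deterministic $\rho\to\infty$, with $T=\rho^2$, and with $W$ under its original law. We rescale time by $T$ and keep the same letters. Thus
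\[
\Gamma_t=Te^{2\pi it/T}+W_t,
\]
and by Lemma~\ref{ac} the increments of $W$ on each half-period have bounded density with respect to Brownian increments.

Put
\[
\lambda=\log T,\qquad\sigma=T^{2/3}\lambda^{1/3},\qquad\kappa=T^{1/3}\lambda^{2/3},
\]
so that $\kappa=\sigma^2/T=\sqrt{\sigma\lambda}$. For each time $t$, define
\[
w_t(y)=\kappa^{-1}\Re\big(e^{-2\pi it/T}(W_{t+\sigma y}-W_t)\big).
\]
Let $\K$ be the set of absolutely continuous $w:\R\to\R$ with $w(0)=0$ and $\int w'^2\le2/3$. It is compact for local uniform convergence. We need two facts. The second is a functional law of the type proved by R\'ev\'esz \cite{revesz}. For fixed $M$ and $\eps$, both hold with probability tending to one.
\begin{itemize}
\item[(1)] $|W_s-W_t|\le C\sqrt{\lambda(1+|s-t|)}$ for all $s,t$.
\item[(2)] In the uniform norm on $[-M,M]$, every $w_t$ is within $\eps$ of $\K$, and every element of $\K$ is within $\eps$ of some $w_t$.
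\end{itemize}
Fact (1) is the Brownian modulus of continuity. For (2), we may replace $W$ by a Brownian motion. Then $w_t$ is $\lambda^{-1/2}$ times a standard real Brownian motion.

By Schilder's theorem, a given $w_t$ is at distance at least $\eps/2$ from $\K$ with probability at most $T^{-1/3-c}$. Take a union bound over a grid of spacing $\sigma/\lambda$, which has $T^{1/3+o(1)}$ points, and interpolate using (1). This proves the first half of (2).

If $\int w'^2<2/3$, then a given $w_t$ is within $\eps/2$ of $w$ with probability at least $T^{-1/3+c}$. A half-period contains $T^{1/3-o(1)}$ disjoint windows, which give independent trials. Applying this to a finite net of $\K$ proves the second half.

We may let $M\to\infty$ and $\eps\to0$ slowly with $T$. The rest of the argument is deterministic.

\medskip\noindent\emph{Local coordinates.}
Near $\Gamma_t$, use the coordinates
\[
z\longmapsto\Big(\frac{\Im\big(e^{-2\pi it/T}(z-\Gamma_t)\big)}{2\pi\sigma},\ \frac{\Re\big(e^{-2\pi it/T}(z-\Gamma_t)\big)}{\kappa}\Big).
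\]
By (1), for bounded $y$ the point $\Gamma_{t+\sigma y}$ has coordinates $(y,\,w_t(y)-2\pi^2y^2)+o(1)$. For all $|y|\le T/(2\sigma)$, its first coordinate is $O(1+|y|)$ and its second is at most $-8y^2+C\sqrt{1+|y|}$.

Take any sequence of times $t=t(T)$. Along a subsequence, $w_t$ converges to some $w\in\K$. The upper boundary of the rescaled convex hull then converges locally uniformly to the least concave majorant $\widehat f$ of
\[
f(y)=w(y)-2\pi^2y^2 .
\]
By (2), every $w\in\K$ is the limit of $w_t$ for a suitable choice of $t(T)$.

\medskip\noindent\emph{Facets.}
Choose $t$ so that $e^{2\pi it/T}$ is the outer normal to the longest facet. In the limit, the endpoints of this facet become two points $y_1\le y_2$ at which $f$ is maximal. Its length is $2\pi\sigma(l+o(1))$, where $l=y_2-y_1$.

Let $g(y)=2\pi^2(y-y_1)(y_2-y)$. On $[y_1,y_2]$, the function $w$ lies below its chord by at least $g$. Integrating by parts on this interval, we get
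\[
-\int w'g'\ge4\pi^2\int g=\int g'^2 .
\]
By the Cauchy--Schwarz inequality, $2/3\ge\int w'^2\ge\int g'^2=4\pi^4l^3/3$. So $l\le l_*:=(2\pi^4)^{-1/3}$.

Conversely, let $l<l_*$. Take $w'(y)=4\pi^2(1+\alpha)y$ for $|y|\le l/2$, and $w'=0$ elsewhere. For small $\alpha>0$ we have $w\in\K$. The function $f$ is maximal exactly at $\pm l/2$. When $w_t\to w$, the upper boundary of the convex hull therefore has no extreme point above any fixed compact subinterval of $(-l/2,l/2)$, for large $T$. So there is a facet of length at least $2\pi\sigma(l-o(1))$.

We conclude that $\mathrm{MFL}/\sigma\to2\pi l_*=(4/\pi)^{1/3}$.

\medskip\noindent\emph{Roughness.}
The boundary of the hull is contained in $\Gamma$. By (1) and the argument leading to \eqref{angle}, two points of $\Gamma$ on the same ray from the origin are at distance $O(\lambda)$. The outermost point of $\Gamma$ on a ray belongs to the boundary of the hull. Up to an error $O(\lambda)=o(\kappa)$, we may therefore maximize over all points of $\Gamma$ in the definition of $\mathrm{MLR}$.

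Since $\kappa/\sigma\to0$, the distance from $\Gamma_t$ to the boundary of the convex hull is $\kappa(\widehat f(0)+o(1))$. Hence $\mathrm{MLR}/\kappa$ converges to $\sup_{w\in\K}\widehat f(0)$. Now
\[
\widehat f(0)=\sup_{p,q>0}\Big(\frac{q\,w(-p)+p\,w(q)}{p+q}-2\pi^2pq\Big).
\]
By the Cauchy--Schwarz inequality, the supremum of the fraction over $w\in\K$ is
\[
\sqrt{\frac23}\,\sqrt{\frac{pq}{p+q}}\le\frac{(pq)^{1/4}}{\sqrt3},
\]
with equality when $p=q$. Therefore
\[
\sup_{w\in\K}\widehat f(0)=\max_{p>0}\Big(\sqrt{p/3}-2\pi^2p^2\Big)=\frac18\Big(\frac3{\pi^2}\Big)^{1/3}.
\]
This completes the proof.
\end{proof}

\end{document}
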